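\documentclass[11pt]{amsart}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\Rep}{\mathop{\rm Rep}\nolimits}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}
\newcommand{\Vol}{\mathop{\rm Vol}\nolimits}
\newcommand{\Fix}{\mathop{\rm Fix}\nolimits}
\newcommand{\rk}{\mathop{\rm rk}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}

\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\Pf}{\medskip\hskip10pt\emph{Proof}. }
\newcommand{\EPf}{\hfill$\Box$\vspace{.4cm}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\V{{\mathbb V}}
\def\I{{\mathbf I}}
\def\O{{\mathcal O}}
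\def\E{{\mathcal E}}
\def\fa{{\mathfrak a}}

\begin{document}

\title[Unitary Matrices and Braid Group Orbits]
{Products of Unitary Matrices and Minimality of the Braid Group Action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pure braid group acts on the moduli space of solutions of $A_1\cdots A_\ell=\I$ in $U(n)$ with prescribed eigenvalues. Suppose that $\ell>5n$, that the eigenvalues avoid finitely many hyperplanes, and that some $A_s$ has infinite order in $PU(n)$. We prove that every orbit is dense, and that the symplectic volume is the only invariant probability measure. In particular, every solution can be braided arbitrarily close to a Lagrangian one.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Fix a collection $\fa=(C_1,\ldots,C_\ell)$ of conjugacy classes in $U(n)$, $n\geq2$, and consider the equation
\begin{equation}\label{E:main}
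A_1\cdots A_\ell=\I\ ,\qquad A_s\in C_s\ .
\end{equation}
Its solvability is decided by a system of affine inequalities on the log eigenvalues \cite{AW,Be,Bi}. Falbel and Wentworth \cite{FW} proved that if there is any solution, then there is a \emph{Lagrangian} one. This means that $A_s=\sigma_s\sigma_{s+1}$, where $\sigma_1,\ldots,\sigma_\ell,\sigma_{\ell+1}=\sigma_1$ are the involutions through Lagrangian subspaces of $\C^n$. The present paper asks how the different solutions of \eqref{E:main} are related to one another.

A solution is a representation $\rho$ of the group $\Gamma_\ell=\langle\gamma_1,\ldots,\gamma_\ell:\gamma_1\cdots\gamma_\ell=1\rangle$ of the $\ell$-punctured sphere, with $\rho(\gamma_s)=A_s$. We write $\Hom_\fa$ for the set of solutions and $\Rep_\fa$ for its quotient by conjugation. The moves
$$
(\ldots,A_s,A_{s+1},\ldots)\longmapsto(\ldots,A_sA_{s+1}A_s^{-1},A_s,\ldots)
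$$
define an action of the braid group on tuples with product $\I$. The pure braid group $P_\ell$ preserves $\Rep_\fa$, together with its natural symplectic form. Which solutions can be approximated by applying these moves to a given one? This is the genus zero case of a problem of Goldman \cite[Problem 2.7]{G3}. Our main result is that, apart from a thin set of eigenvalues, all of them can.

The eigenvalues of solutions of \eqref{E:main} lie in the torus $\mathbf T\subset U(1)^{n\ell}$ of tuples with product $1$. By a \emph{hyperplane} we mean the kernel of a nontrivial character of $\mathbf T$.

\begin{thm*}\label{T:main}
Let $\ell>5n$. There is a finite union $\mathcal H$ of hyperplanes with the following property. Suppose that $\Rep_\fa\neq\emptyset$, that the eigenvalues of $\fa$ lie outside $\mathcal H$, and that some $C_s$ has two eigenvalues whose ratio is not a root of unity. Then every $P_\ell$-orbit in $\Rep_\fa$ is dense, and the normalized symplectic volume is the only $P_\ell$-invariant probability measure.
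\end{thm*}

Neither condition on the eigenvalues can be dropped (see Section \ref{S:examples}). Theorem \ref{T:main} comes from a more precise statement, which also allows multiple eigenvalues. Call $\rho$ \emph{$\Ad$-irreducible} if $\Ad\circ\rho$ is irreducible on $\mathfrak{sl}_n(\C)$. This holds whenever $\rho$ has dense image in $PU(n)$. We say that $\fa$ is in the \emph{stable range} if one of the following holds:
\begin{itemize}
\item[(A)] every $C_s$ has $n$ distinct eigenvalues, and $\ell>5n$;
\item[(B)] $\sum_s\dim C_s>(n^2-1)(n^2+2)$.
\end{itemize}

\begin{thm*}\label{T:class}
Let $\fa$ be in the stable range. Suppose that $\Rep_\fa\neq\emptyset$ and that all of its points are $\Ad$-irreducible. Then the following hold for the action of $P_\ell$.
\begin{enumerate}
\item An invariant real algebraic subset is finite or equal to $\Rep_\fa$.
\item A minimal closed invariant subset is finite or equal to $\Rep_\fa$.
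\item An ergodic invariant probability measure is either carried by a finite orbit or equal to the normalized symplectic volume.
\item If there is a finite orbit, then every $C_s$ has finite order in $PU(n)$.
\end{enumerate}
\end{thm*}

Goldman proved ergodicity of the mapping class group for $SU(2)$ on all surfaces, and conjectured it for all compact groups \cite{G2}. Pickrell and Xia proved the conjecture in genus at least two \cite{PiX1,PiX2}; see \cite{GLX} for $SU(3)$ and the one-holed torus. Ergodicity concerns almost every orbit, and less is known about individual orbits. For $SU(2)$, Previte and Xia treated positive genus \cite{PrX1} and proved minimality on the four-holed sphere for a dense set of boundary conditions \cite{PrX2}. Further results on orbit closures for $SU(2)$ are due to Golsefidy and Tamam \cite{GT}. For the compact components of $PSL_2(\R)$-representations of punctured spheres, orbit closures and invariant measures are described in \cite{BFM,BoM}. Finite braid group orbits in $SL_2(\C)$ are classified in \cite{LLL,BrM}. There is also a classification for automorphism groups of free groups of large rank, acting on representations into any compact group \cite{CDM}. None of these results covers punctured spheres when $n\geq3$.

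Parts (2) and (3) of Theorem \ref{T:class} are deduced from part (1), and part (1) is proved by Hodge theory. Each position of the punctures gives a K\"ahler metric on $\Rep_\fa$. The starting observation is that the volume of an invariant subvariety is then a function on the configuration space, and that its logarithm is plurisubharmonic and grows slowly. It is therefore constant. This forces the tangent spaces of the subvariety to be preserved by the derivative of the period map (Proposition \ref{P:volume}). We show that no proper nonzero subspace has this property if the adjoint bundle is sufficiently negative (Proposition \ref{P:irreducible}). The required negativity is established in Section \ref{S:iso}, for \emph{every} $\Ad$-irreducible representation, after a small motion of the punctures. The bound linear in $n$ comes from replacing the given parabolic weights by equally spaced ones. In Sections \ref{S:twist} and \ref{S:proof} we use twist flows to pass from the Zariski topology to the usual one.

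Several of these steps have antecedents. Subharmonicity of Hodge norms underlies the theorem of the fixed part, and it was brought into dynamics by Forni \cite{Fo} and Filip \cite{Fi}. The effect of isomonodromic deformations on Harder--Narasimhan filtrations was studied by Heu \cite{He}, by Biswas, Heu and Hurtubise \cite{BHH}, and by Landesman and Litt \cite{LL1}. Our treatment of finite orbits follows the rigidity argument of \cite{LL2}. The comparison of Dehn twists with twist flows is that of Goldman and Xia \cite{GX}; for similar arguments on projective surfaces see \cite{CD}.

Some questions remain. We prove nothing outside the stable range, and we do not know whether the bound in (A) has to grow with $n$. When all the classes have finite order in $PU(n)$, we show that infinite orbits are Zariski dense, but not that they are dense.

Finally, here is the result in terms of matrices. It shows that the Lagrangian solutions of \cite{FW} are not only present but are approached by every orbit.

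\begin{thm*}\label{T:matrices}
Let $\fa$ be as in Theorem \ref{T:main}, let $A=(A_s)$ and $A'=(A'_s)$ be solutions of \eqref{E:main}, and let $\varepsilon>0$. Then there are $\beta\in P_\ell$ and $g\in U(n)$ with $\Vert(\beta A)_s-gA'_sg^{-1}\Vert<\varepsilon$ for all $s$. In particular, some pure braid moves $A$ to within $\varepsilon$ of a Lagrangian solution.
\end{thm*}

\section{Unitary Representations}\label{S:unitary}

\subsection{The moduli space}

Suppose that $\Hom_\fa$ is nonempty and consists of irreducible representations. Then $M=\Rep_\fa$ is a compact connected symplectic manifold, and $\Hom_\fa\to M$ is a principal $PU(n)$-bundle (see \cite{MS,AMM} and \cite[Sections 3.3 and 4.1]{FW}). Let $m$ be the symplectic volume, normalized to have mass one.

The space $\Hom_\fa$ is a real algebraic set on which $P_\ell$ acts by polynomial maps. A subset of $M$ is called \emph{algebraic}, or \emph{semialgebraic}, if its preimage in $\Hom_\fa$ is. Since $\Hom_\fa$ is a connected analytic manifold, it is irreducible, and proper algebraic subsets of $M$ have smaller dimension. For the facts from real algebraic geometry used below we refer to \cite{BCR}.

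\begin{lem}\label{L:hyperplanes}
There is a finite union $\mathcal H$ of hyperplanes such that, if the eigenvalues of $\fa$ lie outside $\mathcal H$, then each $C_s$ has distinct eigenvalues and every $\rho\in\Hom_\fa$ is $\Ad$-irreducible.
\end{lem}

\Pf
Suppose first that the eigenvalues lie on no hyperplane at all. Taking determinants on an invariant subspace shows that $\rho$ is irreducible. Each $\rho(\gamma_s)$ generates a dense subgroup of a maximal torus of $PU(n)$. The closure of the image of $\rho$ in $PU(n)$ is therefore connected and of maximal rank. Such a subgroup is conjugate to the image of some $U(n_1)\times\cdots\times U(n_k)$, so by irreducibility it is $PU(n)$.

Hence the set of points of $\mathbf T$ for which some solution fails to be $\Ad$-irreducible is covered by countably many hyperplanes. This set is semialgebraic, so it is a finite union of connected analytic manifolds. By Baire's theorem and analytic continuation, each of these lies in a single hyperplane. To these finitely many hyperplanes we add those on which two eigenvalues of one class coincide.
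\EPf

\subsection{Lattices on the punctured line}\label{S:lattices}

Let $B$ be the space of tuples $p=(p_1,\ldots,p_\ell)$ of distinct points in $\C$, so that $\pi_1(B)=P_\ell$. Let $\widetilde B$ be its universal cover, on which we use the same coordinates. For $p\in\widetilde B$ set $D=p_1+\cdots+p_\ell$. The group $\pi_1(\PP^1\setminus D)$ is identified with $\Gamma_\ell$, so $\rho$ defines a unitary local system on $\PP^1\setminus D$. The point $\infty$ is not a puncture. We write $\O(k)=\O(k\cdot\infty)$, and $K$ for the canonical bundle.

Near $p_s$, a unitary local system has a holomorphic frame
\begin{equation}\label{E:frame}
e_i=(z-p_s)^{\alpha_i}v_i\ ,\qquad 0\leq\alpha_1\leq\alpha_2\leq\cdots<1\ ,
\end{equation}
where the $v_i$ are multivalued orthonormal flat sections. These frames define the \emph{canonical extension} to $\PP^1$, whose sections are the locally bounded holomorphic sections. Let $E$ be the canonical extension for $\rho$. Let $\V$ be the real local system $\Ad\circ\rho$ with fiber $\mathfrak{su}(n)$, and let $V$ be the canonical extension of $\V_\C$. It has rank $r=n^2-1$. Let $V_+\subset V$ be the subsheaf of sections whose norm tends to zero at $D$. The form $\langle X,X'\rangle=-\Tr(XX')$ identifies $V^*$ with $V_+(D)$. The nonzero exponents of $\V_\C$ at $p_s$ are $\dim C_s$ in number, and they are symmetric under $\alpha\mapsto1-\alpha$. So
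\begin{equation}\label{E:degree}
\deg V=-\tfrac12\sum\nolimits_s\dim C_s\ .
\end{equation}

If $\Omega\subset\widetilde B$ is a polydisc, the local systems extend over the complement of the divisors $\{z=p_s\}$ in $\PP^1\times\Omega$. The frames \eqref{E:frame} then make $E$, $V$ and $V_+$ into holomorphic bundles on $\PP^1\times\Omega$. We write $\partial_z$ and $\partial_j$ for the flat derivatives with respect to $z$ and $p_j$, and we put
$$
\xi=\partial_z+\partial_1+\cdots+\partial_\ell\ .
$$
By a \emph{lattice} we mean an extension of one of these flat bundles that is generated near each $p_s$ by sections $(z-p_s)^{k_i}e_i$, $k_i\in\Z$, possibly twisted by some $\O(k)$.

\begin{lem}\label{L:derivative}
If $\sigma$ is a local section of a lattice $\mathcal L$ on $\PP^1\times\Omega$, then $\xi\sigma$ is a section of $\mathcal L$, and $\partial_j\sigma$ is a section of $\mathcal L(p_j)$.
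\end{lem}

\Pf
The operator $\xi$ annihilates $(z-p_s)^\alpha v_i$, and $\partial_j$ multiplies it by $-\alpha\delta_{js}/(z-p_s)$. Both vector fields are holomorphic on $\PP^1\times\Omega$ and tangent to $\{z=\infty\}$.
\EPf

\section{Isomonodromic Deformations}\label{S:iso}

In this section the representation is fixed and the punctures move. Our aim is the following

\begin{prop}\label{P:vanishing}
Let $\fa$ be in the stable range, and let $\rho\in\Hom_\fa$ be $\Ad$-irreducible. Then there is a polydisc $\Omega\subset\widetilde B$ such that $H^0(\PP^1,V(2))=0$ for all $p\in\Omega$.
\end{prop}

\subsection{Equally spaced weights}

Assume that every $C_s$ has distinct eigenvalues. Define lattices
$$
E=E_0\supset E_1\supset\cdots\supset E_n=E(-D)\ ,
$$
where $E_k$ is generated near each $p_s$ by $(z-p_s)e_1,\ldots,(z-p_s)e_k,e_{k+1},\ldots,e_n$. Extend the chain by setting $E_{k+n}=E_k(-D)$. Sections of $V$ are the traceless endomorphisms preserving every $E_k$, and sections of $V_+$ are those taking every $E_k$ into $E_{k+1}$. The quotient $V/V_+$ records the diagonal entries at the punctures. In particular it is abelian, so $[V,V]\subset V_+$.

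Subbundles and quotients of $E$ inherit chains of this periodic type. We define the slope of such a chain by
$$
\mu(S_\bullet)=\frac1{n\rk S}\sum_{k=0}^{n-1}\deg S_k\ .
$$
Up to an additive constant, this is the parabolic slope for the weights $0,1/n,\ldots,(n-1)/n$. So Harder--Narasimhan filtrations exist, and there is no nonzero morphism from a semistable chain to a chain all of whose subobjects have smaller slope \cite{MS}. Tensoring with a line bundle of degree $k$ adds $k$ to all slopes. The shift $S_\bullet\mapsto S_{\bullet+1}$ subtracts $\ell/n$ from all slopes.

\begin{lem}\label{L:semistable}
Suppose that $\rho$ is irreducible and $\ell\geq n$. Then $E_\bullet$ is semistable for all $p$ in some polydisc $\Omega$. For such $p$ we have $H^0(V_+(k))=0$ whenever $k<\ell/n$.
\end{lem}

\Pf
Semistability is an open condition, so suppose that it holds for no $p$. Over a suitable polydisc $\Omega$, the maximal destabilizing subobjects $S_\bullet\subset E_\bullet$ have constant numerical type and form a holomorphic family (the generic Harder--Narasimhan filtration; cf.\ \cite{BHH,LL1}). Let $Q_\bullet=E_\bullet/S_\bullet$. By Lemma \ref{L:derivative}, $\xi$ and $\partial_j$ induce $\O$-linear morphisms
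$$
S_\bullet\longrightarrow Q_\bullet\ ,\qquad b_j:S_\bullet\longrightarrow Q_\bullet(p_j)\ .
$$
The first one vanishes, by the defining property of $S_\bullet$.

At each puncture, $E_k/E_{k+1}$ has length one. Hence, near that puncture, either $S_k=S_{k+1}$ or $Q_k=Q_{k+1}$. In both cases $b_j(S_k)\subset Q_{k+1}(p_j)$. So $b_j$ is a morphism into $Q_{\bullet+1}(p_j)$. All subobjects of this chain have slope less than $\mu(S_\bullet)+1-\ell/n\leq\mu(S_\bullet)$, and therefore $b_j=0$. It follows that $S$ is preserved by $\partial_z=\xi-\sum\partial_j$. This contradicts irreducibility.

For the last statement, a section of $V_+(k)$ is a morphism $E_\bullet\to E_{\bullet+1}(k)$ of semistable chains, and the slopes of these differ by $k-\ell/n$.
\EPf

\subsection{Proof of Proposition \ref{P:vanishing}}

\emph{Case} (A). Take $\Omega$ as in Lemma \ref{L:semistable}, so that $H^0(V_+(k))=0$ for $k\leq5$. Shrink $\Omega$ so that $\dim H^0(V(2))$ is constant, and suppose that this dimension is positive. Then there is a section $\psi$ of $V(2)$ over $\PP^1\times\Omega$ that is nonzero on some fiber. By Lemma \ref{L:derivative}, on each fiber
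$$
[\psi,\xi\psi]\in H^0(V_+(4))\ ,\qquad[\psi,\partial_j\psi]\in H^0(V_+(4)(p_j))\simeq H^0(V_+(5))\ .
$$
These commutators vanish, so $[\psi,\partial_z\psi]=0$.

Fix a fiber on which $\psi\neq0$. If $\psi$ were nilpotent, its diagonal entries at the punctures would vanish, and it would lie in $H^0(V_+(2))=0$. Since $\psi$ is traceless, it therefore has at least two distinct eigenvalues away from a finite set. Let $\Pi_i=(2\pi\sqrt{-1})^{-1}\oint(\lambda-\psi)^{-1}d\lambda$ be the local projections onto its generalized eigenspaces. Because $\partial_z\psi$ commutes with $\psi$,
$$
\partial_z\Pi_i=\frac1{2\pi\sqrt{-1}}\oint(\lambda-\psi)^{-2}\,d\lambda\ \partial_z\psi=0\ .
$$
The traceless combinations of the $\Pi_i$ thus form a nonzero abelian local subsystem of $\V_\C$. This contradicts $\Ad$-irreducibility.

\emph{Case} (B). Choose $\Omega$ so that the splitting type $V\simeq\bigoplus\O(-k_i)$, $k_1\leq\cdots\leq k_r$, is constant. Let $U_k\subset V$ be the sum of the summands with $k_i\leq k$. It is the subbundle generated by the global sections of $V(k)$, and these extend holomorphically over $\Omega$. If $\sigma$ is such a section, then by Lemma \ref{L:derivative} the sections $\xi\sigma$ and $\partial_j\sigma$ take values in $U_{k+1}$ away from their poles. So $\partial_z$ maps $U_k$ to $U_{k+1}$. If $U_k=U_{k+1}\neq0$, this subbundle is flat and hence equal to $V$. Thus $k_{i+1}\leq k_i+1$ for all $i$. If $H^0(V(2))\neq0$, then $k_1\leq2$, and \eqref{E:degree} gives
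$$
\sum\nolimits_s\dim C_s=2\sum\nolimits_ik_i\leq2\bigl(2+3+\cdots+(r+1)\bigr)=r(r+3)\ .
$$
This is excluded by (B).
\EPf

\section{Invariant Subvarieties}\label{S:hodge}

\subsection{The Hodge metric}

Let $\rho$ be irreducible. The tangent space to $\Rep_\fa$ at $[\rho]$ is the image $H$ of $H^1_c(\PP^1\setminus D,\V)$ in $H^1(\PP^1\setminus D,\V)$. As a vector space it does not depend on $p\in\widetilde B$. By \cite{Z}, $H$ is the $L^2$-cohomology of $\V$, and $H_\C=F_p\oplus\overline F_p$, where
$$
F_p=H^0(\PP^1,\E)\ ,\qquad\E=V_+\otimes K(D)\simeq V^*\otimes K\ ,
$$
is the space of holomorphic $L^2$ one-forms. For $v\in H$, let $v^{1,0}$ be its component in $F_p$, and define $J=J_p$ by $(Jv)^{1,0}=\sqrt{-1}\,v^{1,0}$. The \emph{Hodge metric} is
$$
g_p(v,v)=|v^{1,0}|^2\ ,\qquad|\varphi|^2=\sqrt{-1}\int\langle\varphi\wedge\overline\varphi\rangle\ .
$$
The form $g_p(J\cdot,\cdot)$ is a constant multiple of the symplectic form $\int\langle\cdot\wedge\cdot\rangle$. As $[\rho]$ varies, $g_p$ is the usual K\"ahler metric on the moduli space of stable parabolic bundles (cf.\ \cite{Bq}). A pure braid carries $g_p$ to the metric at the corresponding translate of $p$.

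The spaces $F_p$ form a holomorphic subbundle of $H_\C\times\widetilde B$. A local holomorphic section is a form $\varphi=f(z,p)\,dz$, and the derivative $\partial_j[\varphi]$ of its class is represented by $\partial_jf\,dz$. For $\varphi=f\,dz$ and $\psi=h\,dz$ in $F_p$, the quadratic differential $\langle f,h\rangle dz^2$ on $\PP^1$ has at most simple poles, all in $D$. We set
$$
R_j(\varphi,\psi)=\Res_{z=p_j}\langle f,h\rangle\,dz\ .
$$
Then
\begin{equation}\label{E:residues}
R_j(\varphi,\psi)=0\ \text{ for all }j\quad\Longleftrightarrow\quad\langle f,h\rangle\equiv0\ .
\end{equation}
These residues give the derivative of the period map. Indeed, let $\chi$ be a cutoff function equal to $1$ near $p_j$ and $0$ near the other punctures. The closed form $\partial_jf\,dz+d(\chi f)$ represents $\partial_j[\varphi]$, and it is square integrable by Lemma \ref{L:derivative}. Its $(0,1)$-part is $f\bar\partial\chi$. Therefore
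\begin{equation}\label{E:period}
\int\langle\partial_j[\varphi]\wedge\psi\rangle=\int\bar\partial\chi\wedge\langle f,h\rangle\,dz=\pm2\pi\sqrt{-1}\,R_j(\varphi,\psi)\ .
\end{equation}

Now let $t\mapsto p(t)$ be a holomorphic map from the unit disc to $\widetilde B$, with $p'(0)=\eta=(\eta_j)$. Choose an orthonormal basis of $F_{p(0)}$, and take the conjugate basis of $\overline F_{p(0)}$. Then $F_{p(t)}$ is the graph of a symmetric matrix $\Theta_t$, which is holomorphic in $t$ and satisfies $\Theta_0=0$ and $\Vert\Theta_t\Vert<1$. By the Schwarz lemma, $\Vert\Theta_t\Vert\leq|t|$. By \eqref{E:period}, $\Theta'_0$ is the matrix of $\kappa\sum\eta_jR_j$, for a universal constant $\kappa\neq0$.

\begin{dfn}
Let $Y_\eta$ be the $g_p$-symmetric real endomorphism of $H$ given by
$$
g_p(Y_\eta v,w)=\re\Bigl(\kappa\sum\nolimits_j\eta_jR_j(v^{1,0},w^{1,0})\Bigr)\ .
$$
When $\eta$ is the $j$-th basis vector, we write $Y_j$.
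\end{dfn}

\noindent Notice that $Y_{\sqrt{-1}\eta}=-JY_\eta$.

\begin{lem}\label{L:laplacian}
Let $W\subset H$ be a real subspace of dimension $k$, and let $P$ and $P^\perp$ be the $g_{p(0)}$-orthogonal projections onto $W$ and its complement. Let $e^{u(t)}$ be the ratio of the volume elements of $g_{p(t)}$ and $g_{p(0)}$ on $W$. Then
\begin{equation}\label{E:growth}
|u(t)|\leq k\log\frac2{1-|t|}\ .
\end{equation}
On $|t|\leq1/2$, the derivatives of $u$ of each order are bounded in terms of $\dim H$ alone. Finally,
\begin{equation}\label{E:laplacian}
\Delta u(0)=2\Vert P^\perp Y_\eta P\Vert^2+2\Vert P^\perp JY_\eta P\Vert^2\ ,
\end{equation}
where the norms are Hilbert--Schmidt norms.
\end{lem}

\Pf
Write $\Theta=\Theta_t$. Let $x$ be the coordinate vector of $v^{1,0}$ at $t=0$. The $(1,0)$-component of $v$ at $p(t)$ has coordinates $(y,\Theta y)$, where $x=y+\overline{\Theta y}$. Moreover $g_{p(t)}(v,v)=|y|^2-|\Theta y|^2$. Hence
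$$
\frac{1-|t|}{1+|t|}\,|x|^2\leq g_{p(t)}(v,v)\leq\frac{|x|^2}{(1-|t|)^2}\ .
$$
This gives \eqref{E:growth}, and the Cauchy estimates for $\Theta_t$ give the bound on the derivatives.

Solving for $y$, we find $y=x-\overline{\Theta x}+\overline\Theta\Theta x+O(|t|^3)$, and so
$$
g_{p(t)}(v,v)=|x|^2-2\re(x^T\Theta x)+2|\Theta x|^2+O(|t|^3)\ .
$$
Let $Y$ be the real symmetric operator $x\mapsto\overline{\Theta x}$. Relative to $g_{p(0)}$, the metric $g_{p(t)}$ is then represented by $1-2Y+2Y^2+O(|t|^3)$. Taking the determinant of its compression to $W$,
$$
u(t)=-\Tr(PY)+\Vert P^\perp YP\Vert^2+O(|t|^3)\ .
$$
The first term is the real part of a holomorphic function of $t$. In the second term we have $Y=t_1Y_\eta-t_2JY_\eta+O(|t|^2)$, where $t=t_1+\sqrt{-1}\,t_2$. This proves \eqref{E:laplacian}.
\EPf

\subsection{The volume of an invariant set}

\begin{prop}\label{P:volume}
Suppose that all representations in $\Hom_\fa$ are irreducible. Let $Z\subset M$ be a nonempty $P_\ell$-invariant semialgebraic submanifold of dimension $k$, not necessarily closed. Then for almost every point of $Z$, the tangent space to $Z$ is preserved by $Y_j$ and $JY_j$, for all $j$ and all $p\in\widetilde B$.
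\end{prop}

\Pf
A bounded semialgebraic set has finite volume in its own dimension, and $M$ is compact. So the $k$-dimensional volume $\Vol(p)$ of $Z$ in the metric $g_p$ is finite and positive. Since $Z$ is invariant, $\Vol$ descends to a function on $B$.

Fix $p$ and $j$, and consider the line through $p$ on which only $p_j$ varies. Its intersection $L$ with $B$ is a sphere with $\ell\geq3$ punctures. The universal covering of $L$ by the unit disc lifts to a holomorphic map $t\mapsto p(t)\in\widetilde B$ with $p(0)=p$. We apply Lemma \ref{L:laplacian} to the tangent spaces of $Z$, and obtain
$$
\Vol(p(t))=\int_Ze^{u(t)}\,d{\rm vol}_p\ .
$$
We may differentiate under the integral, and at $t=0$ we get
\begin{equation}\label{E:volume}
\nabla\Vol=\int_Z\nabla u\ ,\qquad\Delta\Vol=\int_Z\bigl(\Delta u+|\nabla u|^2\bigr)\ .
\end{equation}
Since $\Delta u(0)\geq0$, the Cauchy--Schwarz inequality gives $\Delta\log\Vol\geq0$ at $t=0$. Any point of $L$ may be taken as the center, so $\log\Vol$ is subharmonic on $L$.

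By \eqref{E:growth}, $\log\Vol$ grows at most linearly in the hyperbolic distance on $L$. In a coordinate $q$ at a puncture of $L$, it is therefore $O(\log\log(1/|q|))$. A subharmonic function with this growth extends subharmonically across $q=0$. Hence $\Vol$ is constant on $L$.

It now follows from \eqref{E:volume} that $\Delta u(0)=0$ almost everywhere on $Z$. By \eqref{E:laplacian}, this is the assertion for the given $p$ and $j$. We apply it to a countable dense set of $p$, and use the continuity of $J$ and $Y_j$ in $p$.
\EPf

\subsection{Irreducibility of the tangent space}

\begin{prop}\label{P:irreducible}
Let $\fa$ be in the stable range, and let $\rho\in\Hom_\fa$ be $\Ad$-irreducible. Let $W\subset H$ be a real subspace preserved by $Y_j$ and $JY_j$, for all $j$ and all $p\in\widetilde B$. Then $W=0$ or $W=H$.
\end{prop}

\Pf
We work over the polydisc $\Omega$ of Proposition \ref{P:vanishing}. There all summands of $V$ have degree at most $-3$. So all summands of $\E\simeq V^*\otimes K$ have degree at least $1$.

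\emph{Step 1: $W$ is a complex subspace.} The hypothesis implies that $Y_jW\subset W\cap JW$. Let $v\in W$ be orthogonal to $W\cap JW$. Then
$$
g_p(Y_jv,Y_jv)=g_p(v,Y_jY_jv)=0
$$
for all $j$. So $R_j(v^{1,0},\psi)=0$ for all $j$ and all $\psi\in F_p$. By \eqref{E:residues}, $v^{1,0}$ is pointwise orthogonal to all sections of $\E$. Since $\E$ is globally generated, $v=0$. Thus $W=JW$ for every $p\in\Omega$.

\emph{Step 2: $\E$ splits.} By Step 1, the orthogonal complement $N$ of $W$ is also its symplectic complement. In particular $N$ is independent of $p$. We get a decomposition into holomorphic subbundles over $\Omega$,
$$
F=F'\oplus F''\ ,\qquad F'=F\cap W_\C\ ,\quad F''=F\cap N_\C\ .
$$
Since $g_p(Y_jW,N)=0$, we have $R_j(F',F'')=0$. By \eqref{E:residues}, the forms in $F'$ are pointwise orthogonal to those in $F''$.

Let $\E'$ and $\E''$ be the subsheaves of $\E$ generated by $F'_p$ and $F''_p$. Orthogonality gives $\rk\E'+\rk\E''\leq r$, and global generation gives $\E'+\E''=\E$. Hence $\E=\E'\oplus\E''$. Since $H^0(\E)=F'_p\oplus F''_p$, we must have
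$$
F''_p=H^0(\E'')\ .
$$
The ranks of $\E'$ and $\E''$ are lower semicontinuous in $p$ and have constant sum. They are therefore constant, and $\E''$ is a holomorphic subbundle over $\PP^1\times\Omega$. Its summands on each fiber have degree at least $1$.

\emph{Step 3: $\E''$ is flat.} Fix $j$. The spaces $H^0(\E''(-p_j))$ form a holomorphic subbundle of $F''$, and they generate $\E''$ away from $p_j$. Let $\varphi=f\,dz$ be a holomorphic section of this subbundle. By Lemma \ref{L:derivative}, $\partial_jf\,dz$ is a section of $\E$. Its class is $\partial_j[\varphi]$, which lies in $N_\C$ because $N$ is constant. So $\partial_jf\,dz\in F''$. This shows that $\partial_j$ preserves $\E''$, which we regard away from $D\cup\{\infty\}$ as a subbundle of $\V_\C\otimes\O$ by means of $dz$.

Similarly, if $\varphi=f\,dz$ is any holomorphic section of $F''$, then $\xi f\,dz$ is a section of $\E$. Since $\partial_zf\,dz$ is exact, the class of this section is $\sum_j\partial_j[\varphi]\in N_\C$. So $\xi$ also preserves $\E''$. It follows that $\partial_z$ preserves $\E''$, which thus defines a local subsystem of $\V_\C$.

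By $\Ad$-irreducibility, either $\E''=0$ or $\E'=0$. Accordingly $N=0$ or $W=0$.
\EPf

\begin{cor}\label{C:zariski}
Let $\fa$ be in the stable range, and suppose that all representations in $\Hom_\fa$ are irreducible. Then the orbit of an $\Ad$-irreducible $[\rho]\in M$ is finite or Zariski dense.
\end{cor}

\Pf
Let $X$ be the Zariski closure of the orbit, and let $k=\dim X$. The points at which $X$ is not nonsingular of dimension $k$ form an invariant algebraic subset of smaller dimension, which therefore misses the orbit. Its complement $Z$ in $X$ is an invariant semialgebraic $k$-manifold containing $[\rho]$. Since $\Ad$-irreducibility is an open condition, it holds on a subset of $Z$ of positive volume. By Propositions \ref{P:volume} and \ref{P:irreducible}, $k=0$ or $k=\dim M$.
\EPf

\subsection{Finite orbits}

We need two results about a smooth connected complex quasi-projective variety $\mathcal U$.
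\begin{itemize}
\item Let $\mathbb L$ be a real orthogonal local system on $\mathcal U$, and choose a normal crossings compactification. Then $H^1(\mathcal U,\mathbb L_\C)$ is spanned by the classes of logarithmic one-forms with values in the canonical extension, all of which are closed, and by their conjugates (Timmerscheidt \cite{Ti}).
\item Let $G$ be a complex linear algebraic group. Then the representations with quasi-unipotent monodromy at infinity are Zariski dense in $\Hom(\pi_1(\mathcal U),G)$ (Esnault and Kerz \cite{EK}).
\end{itemize}

\begin{prop}\label{P:finite}
Let $\fa$ be in the stable range. If some $\Ad$-irreducible $[\rho]\in\Rep_\fa$ has a finite orbit, then every $C_s$ has finite order in $PU(n)$.
\end{prop}

\Pf
Let $B'\to B$ be the finite covering associated to the stabilizer of $[\rho]$. Let $\mathcal U\subset\PP^1\times B'$ be the complement of the divisors $\{z=p_s\}$. Then $\pi_1(\mathcal U)$ contains $\Gamma_\ell$ as a normal subgroup. For $\gamma\in\pi_1(\mathcal U)$, the representation $\rho(\gamma\,\cdot\,\gamma^{-1})$ is conjugate to $\rho$ by a unique element $\tilde\rho(\gamma)\in PU(n)$. This defines a homomorphism $\tilde\rho:\pi_1(\mathcal U)\to PU(n)$, and $\Ad\circ\tilde\rho$ extends $\V$ to $\mathcal U$.

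Choose a normal crossings compactification of $\mathcal U$ containing $\PP^1\times B'$, and let $\omega$ be a logarithmic one-form with values in the canonical extension. On each fiber we have
$$
\omega(\xi)\in H^0(V)\ ,\qquad\omega(\partial_j)\in H^0(V(p_j))\ .
$$
By Proposition \ref{P:vanishing}, these spaces vanish for $p$ in an open set. Hence $\omega=0$, and so $H^1(\mathcal U,\V_\C)=0$.

By Weil's theorem \cite{W}, the conjugacy class of $\tilde\rho$ is open in the variety $\Hom(\pi_1(\mathcal U),PGL_n(\C))$. By the theorem of Esnault and Kerz, $\tilde\rho$ therefore has quasi-unipotent monodromy at infinity. Its monodromy around $\{z=p_s\}$ is the image of $\rho(\gamma_s)$, which is semisimple. So this image has finite order.
\EPf

\section{Twisting Deformations}\label{S:twist}

Throughout this section we assume that all representations in $\Hom_\fa$ are irreducible.

The group $P_\ell$ is generated by finitely many Dehn twists $\tau_c$, where each curve $c$ surrounds two punctures. For each of these curves we choose generators $\delta_1,\ldots,\delta_\ell$ of $\Gamma_\ell$, conjugate in some order to the $\gamma_s$ and with product $1$, such that $c$ is represented by $\delta_1\delta_2$. Put $G=\rho(\delta_1\delta_2)$. Let $\mathbb T(G)$ be the torus of unitary matrices that are polynomials in $G$.

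\begin{dfn}
The \emph{twist} of $\rho$ along $c$ by $t\in\mathbb T(G)$ is obtained by conjugating $\rho(\delta_1)$ and $\rho(\delta_2)$ by $t$, and leaving the other $\rho(\delta_s)$ unchanged. We denote by $O_c(\rho)\subset M$ the set of all these twists.
\end{dfn}

Twisting does not change $G$, so $\mathbb T(G)$ acts transitively on $O_c(\rho)$. The Dehn twist $\tau_c$ acts there as $t=G^{\pm1}$.

\begin{lem}\label{L:generic}
There is a countable union $\Sigma$ of proper algebraic subsets of $M$ such that, for $[\rho]\notin\Sigma$ and each of the chosen curves $c$, the closure of the cyclic group $\langle G\rangle$ acts transitively on $O_c(\rho)$.
\end{lem}

\Pf
Outside a proper algebraic subset, the number $k$ of distinct eigenvalues of $G$ takes its maximal value. Cover this locus by countably many connected open semialgebraic sets, on each of which the eigenvalues $\lambda_1,\ldots,\lambda_k$ are analytic semialgebraic functions with constant multiplicities $m_i$. For $a\in\Z^k$, the function $\lambda^a=\prod\lambda_i^{a_i}$ is either constant on such a set, or else $\{\lambda^a=1\}$ lies in a proper algebraic subset. Let $\Sigma$ be the union of all the algebraic subsets that arise in this way.

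Let $[\rho]\notin\Sigma$, and let $\mathcal R\subset\R^k$ be the span of those $a$ for which $\lambda^a=1$ at $\rho$. We identify $\R^k$ with the Lie algebra of $\mathbb T(G)$. Then the closure of $\langle G\rangle$ has Lie algebra $\mathcal R^\perp$. By Goldman's formula \cite{G1,GX}, the Hamiltonian vector field of $\arg\lambda^a$ is, up to a universal constant, the infinitesimal twist in the direction $(a_i/m_i)$. If $\lambda^a=1$ at $\rho$, then $\lambda^a$ is constant near $\rho$, so this vector field vanishes. Hence the subspace
$$
\mathcal R'=\{(a_i/m_i):a\in\mathcal R\}
$$
acts trivially on $O_c(\rho)$. Since the $m_i$ are positive, $\mathcal R'\cap\mathcal R^\perp=0$. So $\R^k=\mathcal R'\oplus\mathcal R^\perp$, and the lemma follows.
\EPf

Next we arrange the twists into algebraic families. For $w\in\C^n$ put
$$
h_w=\sum_{k=0}^{n-1}\bigl(w_kG^k+\overline w_kG^{-k}\bigr)\ ,\qquad t_w=(\I+\sqrt{-1}\,h_w)(\I-\sqrt{-1}\,h_w)^{-1}\ .
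$$
The $t_w$ form a dense subset of $\mathbb T(G)$. Let $\Phi_{c,w}(\rho)$ be the twist of $\rho$ along $c$ by $t_w$. It is a regular real algebraic function of $(w,\rho)$. We have $\Phi_{c,0}={\rm id}$ and $\Phi_{c,-w}=\Phi_{c,w}^{-1}$. Let $\mathcal G$ be the group of diffeomorphisms of $M$ generated by all the $\Phi_{c,w}$, and let $\Fix$ be its fixed point set.

\begin{lem}\label{L:invariance}
\begin{enumerate}
\item If $X\subset M$ is closed and $P_\ell$-invariant, and $X\setminus\Sigma$ is dense in $X$, then $X$ is $\mathcal G$-invariant.
\item If $\nu$ is a $P_\ell$-invariant probability measure with $\nu(\Sigma)=0$, then $\nu$ is $\mathcal G$-invariant.
\end{enumerate}
\end{lem}

\Pf
For $[\rho]\notin\Sigma$, Lemma \ref{L:generic} shows that $\tau_c$ acts on $O_c(\rho)$ as a minimal translation of a torus. In (1), it follows that $\Phi_{c,w}(X\setminus\Sigma)\subset X$, and we take closures. In (2), the averages of a continuous function along the $\tau_c$-orbit of $[\rho]\notin\Sigma$ converge to its Haar integral over $O_c(\rho)$. So $\nu$ is an average of these Haar measures. Each of them is preserved by $\Phi_{c,w}$, which acts on $O_c(\rho)$ by a translation.
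\EPf

\begin{prop}\label{P:transitive}
Suppose that $\dim M\geq2$, and that every $P_\ell$-invariant algebraic subset of $M$ is finite or equal to $M$. Then $\Fix$ is finite, and $\mathcal G$ is transitive on $M\setminus\Fix$. Moreover, for each $x\notin\Fix$ there is a composition
$$
\Psi_{\bf w}=\Phi_{c_N,w_N}\circ\cdots\circ\Phi_{c_1,w_1}\ ,\qquad{\bf w}=(w_1,\ldots,w_N)\ ,
$$
such that ${\bf w}\mapsto\Psi_{\bf w}(x)$ is a submersion at some point.
\end{prop}

\Pf
The set $\Fix$ is algebraic. It is fixed pointwise by $P_\ell$, since $G^{\pm1}$ is a limit of elements $t_w$. It is not all of $M$, because otherwise a hypersurface in $M$ would be an infinite proper invariant algebraic subset. So $\Fix$ is finite.

Let $x=[\rho]\notin\Fix$. Consider the composition $\Psi_{\bf w}$ in which the sequence $c_1,c_2,\ldots$ runs $k$ times through the list of chosen curves. Let $X_k\subset\Hom_\fa$ be the Zariski closure of the set of conjugates of all the $\Psi_{\bf w}(\rho)$. As the closure of the image of an irreducible variety, $X_k$ is irreducible. Setting some of the parameters equal to zero shows that $X_k\subset X_{k+1}$, and that $\Phi_{c,w}(X_k)\subset X_{k+1}$. For reasons of dimension, $X_k=X_{k+1}$ for some $k$. Then $X_k$ is invariant under all the $\Phi_{c,w}$, and hence under $P_\ell$.

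The image of $X_k$ in $M$ is irreducible and is not a point. By hypothesis it is all of $M$. So the semialgebraic set $\{\Psi_{\bf w}(x)\}$ has full dimension, and by Sard's theorem ${\bf w}\mapsto\Psi_{\bf w}(x)$ is a submersion somewhere. In particular, the $\mathcal G$-orbit of $x$ has an interior point, and so it is open. Since $M\setminus\Fix$ is connected, it is a single orbit.
\EPf

\section{Proof of the Main Theorem}\label{S:proof}

\emph{Proof of Theorem \ref{T:class}}. Part (1) follows from Corollary \ref{C:zariski} and an application of the same two propositions to sets with finite orbits. Indeed, let $X$ be an invariant algebraic subset of dimension $k$. Its nonsingular points of dimension $k$ form an invariant semialgebraic manifold, all of whose points are $\Ad$-irreducible. By Propositions \ref{P:volume} and \ref{P:irreducible}, $k=0$ or $k=\dim M$. Part (4) is Proposition \ref{P:finite}.

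By Proposition \ref{P:vanishing}, $\E$ has nonzero sections, so $\dim M\geq2$. Thus Proposition \ref{P:transitive} applies.

For part (2), let $X$ be an infinite minimal closed invariant set. By (1) it is Zariski dense. Suppose that a proper algebraic subset contained a nonempty relatively open subset of $X$. By minimality and compactness, finitely many translates of this open subset would cover $X$. Then $X$ would lie in a proper algebraic subset, which is impossible. By Baire's theorem, $X\setminus\Sigma$ is therefore dense in $X$. By Lemma \ref{L:invariance}, $X$ is $\mathcal G$-invariant. Since $X$ is infinite, it contains $M\setminus\Fix$, and so $X=M$.

For part (3), we first prove the following.

\medskip
\noindent{\bf Claim:} \emph{If $\nu$ is an invariant probability measure without atoms, then $m\ll\nu$.}
\medskip

Choose an irreducible algebraic subset $X$ of least dimension with $\nu(X)>0$. Distinct translates of $X$ have the same measure, and they meet in $\nu$-null sets. So there are only finitely many of them. Their union is an invariant algebraic set, and it is infinite because $\nu$ has no atoms. By (1) and the irreducibility of $M$, we get $X=M$. Thus all proper algebraic subsets are $\nu$-null. In particular $\nu(\Sigma)=0$, and $\nu$ is $\mathcal G$-invariant by Lemma \ref{L:invariance}.

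Pick a point $x_0\notin\Fix$ in the support of $\nu$. Choose $\Psi_{\bf w}$ as in Proposition \ref{P:transitive}, so that ${\bf w}\mapsto\Psi_{\bf w}(x_0)$ is a submersion at ${\bf w}_0$. Let $\nu_x$ be the image under ${\bf w}\mapsto\Psi_{\bf w}(x)$ of normalized Lebesgue measure on a ball about ${\bf w}_0$. Since $\nu$ is $\mathcal G$-invariant,
$$
\nu=\int_M\nu_x\,d\nu(x)\ .
$$
By the implicit function theorem, there are a nonempty open set $U\subset M$ and a constant $C>0$ such that $\nu_x\geq Cm$ on $U$, for all $x$ near $x_0$. Hence $m\ll\nu$ on $U$. The $\mathcal G$-translates of $U$ cover $M\setminus\Fix$, and this proves the claim.

Applying the claim to the restriction of $m$ to an invariant set of positive measure, we see that $m$ is ergodic. Now let $\nu$ be any ergodic invariant probability measure. If it has an atom, it is carried by a finite orbit. If not, then $m\ll\nu$. Distinct ergodic measures are mutually singular, so $\nu=m$.
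\EPf

\emph{Proof of Theorem \ref{T:main}}. Take $\mathcal H$ from Lemma \ref{L:hyperplanes}. Then $\fa$ satisfies (A), and Theorem \ref{T:class} applies. By part (4) there is no finite orbit. Every orbit closure contains a minimal set, which is $\Rep_\fa$ by part (2). By part (3), $m$ is the only ergodic invariant probability measure, and hence the only invariant one.
\EPf

\emph{Proof of Theorem \ref{T:matrices}}. The first statement says that the orbit of $[A]$ is dense. For the second, take $A'$ to be Lagrangian, which is possible by \cite[Theorem 1]{FW}. A conjugate of a Lagrangian solution is again Lagrangian.
\EPf

\section{Examples}\label{S:examples}

The hypotheses of Theorem \ref{T:main} are easy to meet in any rank. For instance, it suffices that $\Rep_\fa\neq\emptyset$ and that the eigenvalues satisfy no multiplicative relation other than those coming from $\det(A_1\cdots A_\ell)=1$.

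For $n=2$ the exceptional hyperplanes can be listed. Suppose that no $C_s$ is central, and let $\theta_s\in(0,\pi]$ be the angle of the corresponding rotations in $PU(2)=SO(3)$. Condition (B) reads $\ell\geq10$. A representation that is not $\Ad$-irreducible preserves a line in $\R^3$. If some generator reverses this line, then its angle is $\pi$. Otherwise all the generators are rotations about the line. So Theorem \ref{T:class} gives minimality and unique ergodicity whenever $\Rep_\fa\neq\emptyset$, $\ell\geq10$, and
\begin{itemize}
\item no $\theta_s$ equals $\pi$;
\item no sum $\pm\theta_1\pm\cdots\pm\theta_\ell$ lies in $2\pi\Z$;
\item some $\theta_s/\pi$ is irrational.
\end{itemize}

Conditions of both types in Theorem \ref{T:main} are needed. Take $\theta_1=\theta_2=\pi$, and let the remaining angles be arbitrary. Two half-turns about suitable axes perpendicular to a given line, together with rotations about that line, have product $1$. Lift these rotations to a solution in $U(2)$. The solutions whose image in $SO(3)$ preserves a line form a nonempty closed invariant set. It has dimension at most $\ell-2$, whereas $\Rep_\fa$ has dimension $2\ell-6$ when it contains an irreducible representation. So some hyperplanes must be removed. On the other hand, any solution with finite image in $PU(n)$ has a finite orbit. The icosahedral group gives $\Ad$-irreducible examples of this kind for every $\ell\geq3$, so the alternative in Theorem \ref{T:class} (4) cannot be ruled out by $\Ad$-irreducibility of $\rho$.

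\frenchspacing

\end{document}
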